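\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{Theo}{Theorem}[section]
\newtheorem{Prop}[Theo]{Proposition}
\newtheorem{Lemm}[Theo]{Lemma}
\newtheorem{Coro}[Theo]{Corollary}
\newtheorem{Rema}[Theo]{Remark}
\newcommand{\RR}{\mathbb R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cC}{\mathcal C}
\newcommand{\one}{\mathbf 1}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Proof}[1]{\medskip\noindent\textit{Proof of #1.}}
\newcommand{\QED}{\quad Q.E.D.\medskip}

\begin{document}

\title{The Vlasov--Maxwell limit for a system of small rigid charges\\
in a weak random radiation field}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
Elskens, Kiessling and Ricci derived a regularized Vlasov equation for
particles coupled to a scalar wave, as a first step toward the
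Vlasov--Maxwell equations. Here the unregularized relativistic
Vlasov--Maxwell equations are derived from the deterministic,
energy-conserving dynamics of $N$ rigid charges of radius $N^{-\beta}$, for
$1/3\le\beta<4/7$. The limit holds on every time interval on which a smooth
solution exists. The particles are initially independent, and the initial
field contains an arbitrarily weak random wave. For $\beta>1/2$ the force in
a single collision is unbounded as $N\to\infty$. Such collisions are
controlled by causality: the charges cannot react to incoming radiation
before it reaches them.
\end{abstract}

\section{Introduction}

The relativistic Vlasov--Maxwell equations for a phase space density $f$ and
a field $F=(E,B)$ are
\begin{equation}\label{VM}
\partial_tf+v\cdot\nabla_xf+\cL(F,p)\cdot\nabla_pf=0,\qquad
\cL(F,p)=E+v\times B,\qquad v(p)=\frac{p}{\sqrt{1+|p|^2}},
\end{equation}
together with Maxwell's equations for the charge density $\int f\,dp$ and
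the current $\int vf\,dp$. They are believed to express a law of large
numbers for charged particles. A point charge has infinite self-energy, so
one gives the particles a radius $r$ and lets $r\to0$ as $N\to\infty$.

Elskens, Kiessling and Ricci \cite{EKR} began this program. They extended
the method of Braun and Hepp \cite{BH} to a scalar wave field at fixed $r$.
They left open the electromagnetic case, the removal of the regularization,
and the treatment of random field data. Golse \cite{Golse} treated the
Maxwell field at fixed $r$, and Lazarovici \cite{Laz} reached
$r=N^{-\beta}$ with $\beta<1/12$. A different microscopic model is
discussed in \cite{KE}.

More is known for instantaneous forces; see \cite{HJ} and its references.
For the three-dimensional Coulomb force on arbitrary time intervals, cutoff
exponents below $1/3$, $7/18$ and $5/12$ were reached in \cite{LP},
\cite{Grass} and \cite{FP}, respectively. The cutoff has been removed in two
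dimensions \cite{DJ} and in the presence of velocity diffusion \cite{FW}.
He and Lin \cite{HL} removed it for the deterministic three-dimensional
system on a short time interval.

The problem changes its nature at $r=N^{-1/2}$. A passage with impact
parameter $b\ge r$ and relative speed of order one transfers the momentum
$1/(Nb)$, with sensitivity $1/(Nb^2)$. For $r\ll N^{-1/2}$ this sensitivity
is unbounded, and so is the force. At the same time, the mean field predicts
positions no better than $N^{-1/2}$. It therefore cannot tell whether the
impact parameters are typical or have all become as small as $r$. For
retarded forces there is also no Liouville theorem for the particle
variables alone.

In this paper we pass this threshold. Theorem \ref{main} derives \eqref{VM}
from the Abraham model, self-interaction included, for $r=N^{-\beta}$ with
$1/3\le\beta<4/7$. There is no restriction on the size of the data or the
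length of the time interval, and the equations of motion contain no noise.
We do use the freedom, pointed out in \cite{EKR}, to take the initial field
random: we add to it a weak, compactly supported wave which is independent
of the particles. If its amplitude tends slowly to zero, the limit is any
prescribed smooth solution of \eqref{VM}. If its amplitude is fixed, the
limit holds for almost every wave, with the same wave serving for all $N$.

The mechanism is as follows. Consider two charges which are about to meet,
and a short plane pulse which crosses them just before they do. The pulse
shifts their impact parameter by an amount proportional to its amplitude.
It has crossed many other charges earlier, but no signal from these can
overtake it. Hence the incoming state of the pair is independent of the
amplitude, however unstable the preceding motion was. Pulses of
successively shorter length then spread out the impact parameters on
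successively finer scales. Pairs with nearly equal velocities are hardly
separated by a pulse. They are rare, and we treat them by momentum balance.

The comparison with independent characteristics up to a stopping time
follows \cite{LP,Laz}. Sorting encounters by distance and relative speed
comes from \cite{Grass,FP}. Keeping the singular forces inside groups of
bounded size is also a feature of \cite{HL}. Noise is known to prevent the
collapse of point vortices \cite{FGP}, and random data are known to improve
the Cauchy theory of wave equations \cite{BT}. To our knowledge, the use of
causality to extract fresh randomness from a closed particle--field system
is new in this subject.

Two things are not achieved. One expects the limit to hold for every
$\beta<1$, which is the range in which the self-energy vanishes. One also
expects the random wave to be unnecessary. Our proof needs both the wave
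and the condition $\beta<4/7$.

\section{The field \& $N$-body problem}

\subsection{The dynamical system}

Let $\varrho$ be a smooth radial probability density supported in the unit
ball. Put $\varrho_r=r^{-3}\varrho(\cdot/r)$ and
$\chi=\varrho_r*\varrho_r$. The particles $z_i(t)=(q_i(t),p_i(t))$ and the
field $F^N=(E^N,B^N)$ obey
\begin{gather}
\dot q_i=v(p_i),\qquad \dot p_i=\cL\big((\varrho_r*F^N)(t,q_i),p_i\big),
\label{Newton}\\
\partial_tE^N=\curl B^N-\frac1N\sum_jv(p_j)\varrho_r(\cdot-q_j),\qquad
\partial_tB^N=-\curl E^N,\label{Maxwell}
\end{gather}
with $\operatorname{div}E^N=\frac1N\sum_j\varrho_r(\cdot-q_j)$ and
$\operatorname{div}B^N=0$. For field data in $H^\infty=\bigcap_kH^k$ there
is a unique global solution, and it conserves the energy
$\frac1N\sum_i\sqrt{1+|p_i|^2}+\frac12\|F^N\|_{L^2}^2$ \cite{KS,BDD}. We
write $q_{ij}=q_i-q_j$, $p_{ij}=p_i-p_j$ and
$\mu^N_t=\frac1N\sum_i\delta_{z_i(t)}$.

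\subsection{The initial data}

Fix a probability density $f_0\in C_c^\infty(\RR^6)$ and a field
$F_0\in H^\infty$ satisfying the two divergence constraints. Fix $T$ such
that these data launch a smooth solution $(f^0,F^0)$ of \eqref{VM} on
$[0,T]$, with $|p|\le P$ on the support of $f^0$. The global regularity
theorem announced in \cite{OAI} would allow every $T$; we do not use it.

Let $|q|\le R_0$ on $\supp f_0$. A Lipschitz path $(x,p)$ is
\emph{admissible} if $\dot x=v(p)$, $|p|\le P+2$ and $|x|\le R_0+T+1$. Paths
are continued to $t<0$ with constant velocity. For a unit vector $\omega$,
the \emph{phase} $s=t-\omega\cdot x(t)$ of an admissible path increases at a
rate in $[c,2]$. Constants $c,C>0$ never depend on $N$ or on the random data.

Let $\Omega$ be the finite set of directions given by Lemma \ref{dir} below;
it depends only on $P$. Take $\psi\in C_c^\infty((0,5))$ with $\psi=1$ on
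$[2,3]$. For $\omega\in\Omega$, $h\in\{\frac12,\frac14,\dots\}$ and
$k\in\mathbb Z$, let the amplitudes $a_{\omega,h,k}$ be independent and
uniform on a centered unit square in $\omega^\perp$. For $\kappa>0$ put
\begin{equation}\label{Psi}
\Psi_\omega(s)=\kappa\sum_{h,k}\frac{h^2}{(\log h)^2}\,
a_{\omega,h,k}\,\psi(s/h-k),\qquad A_\omega=\dot\Psi_\omega .
\end{equation}
Each term is a \emph{pulse} of \emph{scale} $h$ which \emph{starts} at the
phase $kh$. The series converges in $C^2$, with norm at most $C\kappa$. The
associated \emph{wave} is the free Maxwell field
\[
W(t,x)=\sum_{\omega\in\Omega}\big(\dot A_\omega,\ \omega\times\dot A_\omega\big)
(t-\omega\cdot x).
\]
To make its energy finite, take $\zeta\in C_c^\infty$ equal to one for
$|x|\le R_0+2T+2$, and set
\[
W_0=\sum_\omega\Big(\curl\big[\zeta\,\omega\times A_\omega(-\omega\cdot x)\big],\
-\curl\big[\zeta A_\omega(-\omega\cdot x)\big]\Big).
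\]
Then $W_0$ is continuous, divergence-free and compactly supported, and
$|W_0|\le C\kappa$. Its free evolution equals $W$ wherever an admissible
path can be during $[0,T]$.

Let $\mathsf C_z$ be the field of a unit point charge at $q$ which has always
moved with momentum $p$, where $z=(q,p)$. Let $z_1,z_2,\dots$ be independent
with density $f_0$, and independent of the amplitudes. The Cauchy data are
\begin{equation}\label{data}
z_i(0)=z_i,\qquad
F^N(0)=\varrho_r*\Big(F_0+W_0+\int\mathsf C_z\,(\mu^N_0-f_0)(dz)\Big).
\end{equation}
The last term enforces Gauss' law. After convolution, its expected squared
$L^2$ norm is at most $C/(Nr)$.

\subsection{The retarded forces}

Let $(x,p)$ be an admissible test path and $(y,\pi)$ an admissible source.
Define the retarded time $\tau=\tau(t)$ by $t-\tau=|x(t)-y(\tau)|$, and put
$\Xi=x(t)-y(\tau)$ and $\varpi=\pi(\tau)$. Then $c\le\dot\tau\le C$, and
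\begin{equation}\label{comparable}
c|\Xi(t)|\le|x(t')-y(t')|\le2|\Xi(t)|\qquad(\tau\le t'\le t).
\end{equation}
By the Li\'enard--Wiechert formulas \cite{Spohn}, the force exerted by the
source is
\begin{equation}\label{LW}
\Phi=H(\Xi,p,\varpi)+G(\Xi,p,\varpi)\,\dot\varpi .
\end{equation}
Here $H$ and $G$ are smooth for $\Xi\neq0$ and homogeneous in $\Xi$ of
degrees $-2$ and $-1$.

Let $\Phi_{ij}$ be the average of $\Phi$ with respect to $\chi(\xi)d\xi$,
for the test path $(q_i-\xi,p_i)$ and the source $z_j(\cdot)$. Let
$F^{\rm in}$ be the smooth free field with data
$F_0-\int\mathsf C_zf_0\,dz$. By linearity of Maxwell's equations,
\begin{equation}\label{force}
\dot p_i=\cL\big(\chi*(F^{\rm in}+W)(t,q_i),p_i\big)+\frac1N\sum_j\Phi_{ij}.
\end{equation}

Fix a smooth $\Theta$ which vanishes on $[0,\frac18]$ and equals one on
$[\frac14,\infty)$. For a length $\ell=\ell(t)\in(0,1]$ with
$|\dot\ell|\le1$, the \emph{far force} is $\Phi_\ell=\Theta(|\Xi|/\ell)\Phi$.
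Define also
\[
Q_\omega(p)e=e+\omega\,\frac{v\cdot e}{1-\omega\cdot v}.
\]
The next lemma compares forces without differentiating an acceleration or a
wave field.

\begin{Lemm}\label{compare}
Consider two test paths, two sources and two waves, the second of each
carrying a tilde. Suppose $|\dot{\tilde p}|+|\dot{\tilde\pi}|\le C$ and
$|\dot\pi|\le C+n$ for some function $n\ge0$. Put
\[
\alpha=|x-\tilde x|(t)+|y-\tilde y|(\tau),\quad
\alpha'=|\pi-\tilde\pi|(\tau),\quad
w=\frac1{|\Xi|+\ell}+\frac1{|\tilde\Xi|+\ell}.
\]
Then $\Phi_\ell-\tilde\Phi_\ell=\dot U+V$, where
\begin{equation}\label{UV}
|U|\le Cw(\alpha+\alpha'),\qquad
|V|\le C\big(w^3\alpha+w^2(\alpha'+|p-\tilde p|)+w\,n(\tau)\big).
\end{equation}
Likewise $\cL(W(t,x),p)-\cL(\tilde W(t,\tilde x),\tilde p)=\dot U_W+V_W$,
where
\begin{equation}\label{UVW}
U_W=\sum_\omega Q_\omega(\tilde p)\big(A_\omega(s)-\tilde A_\omega(\tilde s)\big),
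\qquad
|V_W|\le C\big(|x-\tilde x|+|p-\tilde p|+\|A-\tilde A\|_\infty\big).
\end{equation}
\end{Lemm}

\Proof{Lemma \ref{compare}}
The equation for the retarded time gives $|\tau-\tilde\tau|\le C\alpha$.
Hence $|\Xi-\tilde\Xi|\le C\alpha$ and
$|\varpi-\tilde\varpi|\le C\alpha+\alpha'$. Absorb the cutoff into $H$ and
$G$, and take $U=\tilde G(\varpi-\tilde\varpi)$. Then
\[
V=(H-\tilde H)+(G-\tilde G)\dot\varpi-\dot{\tilde G}(\varpi-\tilde\varpi).
\]
We have $w\ge c$ and $|\dot{\tilde G}|\le Cw^2$. Bound the differences of $H$
and $G$ by homogeneity, except on the part of $\dot\varpi$ due to $n$, where
we use $|G-\tilde G|\le Cw$. This gives \eqref{UV}. Since
$\cL(W,p)=\sum_\omega Q_\omega(p)\frac d{dt}A_\omega(s)$ and $\dot A_\omega$
is bounded, the same computation gives \eqref{UVW}.\QED

Let $\Phi^0_{ij}=\cL((\chi*\mathsf C_{z_j(t)})(q_i),p_i)$ be the
instantaneous approximation of $\Phi_{ij}$.

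\begin{Lemm}\label{inst}
For admissible paths, $\Phi^0_{ii}=0$,
$|\Phi^0_{ij}|\le C(|q_{ij}|+r)^{-2}$, and
\[
\int_0^t|\Phi_{ij}-\Phi^0_{ij}|\le\frac Cr\int_0^t|\dot p_j|,\qquad
\Big|\int_{0}^t(\Phi^0_{ij}+\Phi^0_{ji})\Big|
\le\frac Cr\Big(1+\int_0^t(|\dot p_i|+|\dot p_j|)\Big).
\]
\end{Lemm}

\Proof{Lemma \ref{inst}}
Write $v_i=v(p_i)$, and let $\phi_j$ be the even function with Fourier
transform $\hat\chi(k)/(|k|^2-(v_j\cdot k)^2)$. Then
\[
\Phi^0_{ij}=-(1-v_i\cdot v_j)\nabla\phi_j(q_{ij})
-v_j\,(v_i-v_j)\cdot\nabla\phi_j(q_{ij}),
\]
which gives the first two claims. The transform of $\phi_i-\phi_j$ contains
the factor $(v_i-v_j)\cdot k$. Therefore
\[
\Phi^0_{ij}+\Phi^0_{ji}=\big((v_i-v_j)\cdot\nabla\big)\Pi(q_{ij};v_i,v_j),
\]
where $\hat\Pi$ is $\hat\chi$ times a smooth symbol of degree $-2$. Thus
$|\Pi|+|\partial_v\Pi|\le C/r$, and the chain rule gives the last claim.

The term $H$ in \eqref{LW} is the force of a charge which moves uniformly
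after time $\tau$. It differs from the unsmeared instantaneous force by at
most $C|\Xi|^{-2}\int_\tau^t|\dot p_j|$. By \eqref{comparable} and Fubini's
theorem, the time integrals of this error and of $|G\dot\varpi|$ are at most
$C\int_0^t|\dot p_j|\,|q_{ij}-\xi|^{-1}$. Finally
$\chi*|\cdot|^{-1}\le C/r$.\QED

\section{The Vlasov--Maxwell model}

From now on $N$ is large, and
\[
L=\log N,\qquad\lambda=L^{3/4}.
\]
Thus $e^{C\lambda}=N^{o(1)}$ and $L/\lambda^2\to0$. A wave is called
\emph{smooth} if only finitely many scales are kept in \eqref{Psi}. All
statements of this section hold for every choice of the amplitudes.

\subsection{Existence and stability}

We use the Glassey--Strauss theorem \cite{GS}, in the form recalled in
\cite{LS}. Data $f_0\in C_c^\infty$ and $F_0\in H^\infty$ satisfying the
constraints launch a unique smooth solution, which can be continued as long
as the momentum support stays bounded.

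\begin{Prop}\label{stab}
There is $\kappa_0>0$ such that, for $\kappa\le\kappa_0$ and every smooth
wave, the data $(f_0,F_0+W_0)$ launch a smooth solution on $[0,T]$. Its
momenta are at most $P+1$, and its field is bounded by $C$ along admissible
paths. Let $\Delta z=(\Delta q,\Delta p)$ be the difference of admissible
characteristics of two such solutions, and put
$\varepsilon=\|\Delta A\|_\infty+1/N$. Then, for all $t,t'\in[0,T]$,
\begin{align}
|\Delta z(t)|&\le e^{C\lambda}\big(|\Delta z(t')|+\varepsilon\big),\label{bilip}\\
|\Delta p(t)-\Delta p(t')|&\le
e^{C\lambda}\big(|\Delta q(t')|+|t-t'|\,|\Delta p(t')|+\varepsilon\big).\label{short}
\end{align}
\end{Prop}

\Proof{Proposition \ref{stab}}
Work first on an interval where the momenta are at most $P+1$. The force is
$\cL(F^{\rm in}+W,p)+\int\Phi\,f_0\,dz$, where the source in $\Phi$ is the
characteristic starting at $z$. Under $f_0\,dz$ the vector $\Xi$ has the
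density
\[
\int f(t-|\Xi|,x-\Xi,\pi)\big(1-v(\pi)\cdot\Xi/|\Xi|\big)\,d\pi,
\]
which is the flux through the backward light cone. This density is bounded
and has bounded support. The field bound now follows from the
Li\'enard--Wiechert formulas and Gronwall's lemma.

Let $e_*$ be the supremum of $e^{-\lambda t}|\Delta p(t)|$ over time and over
pairs of characteristics with a common initial point in $\supp f_0$. Apply
Lemma \ref{compare} with $\ell=1/N$ and integrate over the sources. The
omitted near force is $O(1/N)$. Since
$\alpha'\le e_*e^{\lambda(t-|\Xi|)}$, we obtain
$\frac d{dt}\Delta p=\dot U+V$ with
\[
|U|\le C\Big(|\Delta q|+\varepsilon+\frac{e_*e^{\lambda t}}{\lambda}\Big),\qquad
|V|\le C\Big(L|\Delta q|+|\Delta p|+\varepsilon+\frac L\lambda e_*e^{\lambda t}\Big).
\]
Here we used $\int we^{-\lambda|\Xi|}f_0\,dz\le C/\lambda$, which follows
from the Cauchy--Schwarz inequality. For a common initial point these bounds
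give $e_*\le C\varepsilon+CL\lambda^{-2}e_*$, so $e_*\le C\varepsilon$. For
general characteristics, Gronwall's lemma for
$\lambda|\Delta q|+|\Delta p-U|$, in either time direction, gives
\eqref{bilip}. Inserting \eqref{bilip} into the bounds for $U$ and $V$ gives
\eqref{short}.

Finally compare with $W=0$, using one fixed large $N$. If $\kappa_0$ is
small, \eqref{bilip} keeps the momenta below $P+\frac12$, so the solution
continues to time $T$.\QED

\begin{Coro}\label{limit}
Let $\kappa\le\kappa_0$, and keep only the scales $h\ge1/N$ in \eqref{Psi}.
As $N\to\infty$, the characteristics converge uniformly on
$[0,T]\times\supp f_0$, at the rate $N^{-1+o(1)}$, to maps $Z^\kappa_t$. The
densities converge uniformly, and the fields converge in $C([0,T],L^2)$. The
limit $(f^\kappa,F^\kappa)$ is an energy-conserving weak solution with data
$(f_0,F_0+W_0)$, and $f^\kappa_t$ is the image of $f_0$ under $Z^\kappa_t$.
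As $\kappa\to0$, these objects converge in the same senses to those of
$(f^0,F^0)$, uniformly in the amplitudes.
\end{Coro}

\Proof{Corollary \ref{limit}}
The discarded scales contribute $O(1/N)$ to $A$. Apply \eqref{bilip} forward
in time for the characteristics and backward in time for the densities. The
currents then converge in $L^2$, and so do the fields. These convergences
allow passage to the limit in the equations and in the energy. For
$\kappa\to0$ argue in the same way with $N\asymp1/\kappa$.\QED

\subsection{The response to a pulse}

Assume from now on that $1/L\le\kappa\le\kappa_0$, and put
$\kappa_*=\kappa/L^2$. Define
\begin{equation}\label{M}
M_\omega(p)e=\frac{Dv(p)Q_\omega(p)e}{1-\omega\cdot v}
=\frac{\sqrt{1-|v|^2}}{1-\omega\cdot v}
\Big(e+(\omega-v)\frac{v\cdot e}{1-\omega\cdot v}\Big).
\end{equation}

\begin{Lemm}\label{response}
Let $N^{-1/2}\le h\le N^{-1/10}$. Suppose two smooth waves differ only in
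pulses of direction $\omega$ which start at or after $s_0$. Suppose that
those starting before $s_0+5h$ have scale at most $h$. Consider their
characteristics from a common point of $\supp f_0$. As long as one of them
has phase $s\le s_0+4h$,
\begin{equation}\label{resp1}
|\Delta p|\le C\kappa_*h,\qquad|\Delta q|\le C\kappa_*h^2 .
\end{equation}
If in addition the initial phase is at most $s_0$, then
\begin{equation}\label{resp2}
\Delta q=M_\omega(p)\,\Delta\Psi_\omega(s)+O(N^{o(1)}h^3).
\end{equation}
\end{Lemm}

\Proof{Lemma \ref{response}}
Smooth solutions of \eqref{VM} propagate at speed at most one. So the two
solutions agree where $s\le s_0$, and we may discard all differences in
pulses starting at or after $s_0+5h$. Then
$\|\Delta A\|_\infty\le C\kappa_*h$, and \eqref{bilip} gives
$|\Delta z|\le N^{o(1)}h$. A characteristic spends a time $O(h)$ in the slab
$s_0\le s\le s_0+4h$, so there $|\Delta q|\le N^{o(1)}h^2$.

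Use Lemma \ref{compare} as in the proof of Proposition \ref{stab}. A
retarded source has no larger phase than the test particle. Hence
$\alpha\le N^{o(1)}h^2$, and $\alpha'$ vanishes unless both $\Xi$ and
$\tilde\Xi$ lie in the paraboloid $|\Xi|-\omega\cdot\Xi\le5h$. The integral
of $|\Xi|^{-1}$ over a bounded part of this paraboloid is $O(h)$. Therefore
$\int|U|f_0\,dz\le N^{o(1)}h^2$. The time integrals of $\int|V|f_0\,dz$ and
$|V_W|$ across the slab obey the same bound. By \eqref{UVW},
\[
\Delta p(t)=\big[Q_\omega(p)\,\Delta A_\omega(s)\big]_{t_0}^t+O(N^{o(1)}h^2),
\]
where $t_0\ge0$ is the first time at which $s\ge s_0$. This gives
\eqref{resp1}. If $s(0)\le s_0$, the term at $t_0$ vanishes. Since $p$
varies by $O(h)$ in the slab and $ds=(1-\omega\cdot v)dt$, one more
integration gives \eqref{resp2}.\QED

\begin{Lemm}\label{dir}
There are a finite set $\Omega\subset S^2$ and $c_1>0$ with the following
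property. For distinct $p_1,p_2$ of size at most $P+2$, some
$\omega\in\Omega$ is \emph{adapted} to them, meaning that
\[
\big|\mathsf P\big(M_\omega(p_1)-M_\omega(p_2)\big)e\big|\ge c_1|p_1-p_2|\,|e|
\qquad(e\perp\omega).
\]
Here $\mathsf P$ is the orthogonal projection onto $(v(p_1)-v(p_2))^\perp$.
\end{Lemm}

\Proof{Lemma \ref{dir}}
First let $\omega$ be a point where the line through the two velocities
meets $S^2$. Parametrize this line as $v=\omega-\sigma n$ with $|n|=1$ and
$\sigma>0$. Then $g=\omega\cdot n\ge c$, and so $|\mathsf Pe|\ge c|e|$. The
projection annihilates the last term of \eqref{M}. The scalar factor in
\eqref{M} equals $g^{-1}\sqrt{2g/\sigma-1}$, whose derivative in $\sigma$ is
at most $-c$. This proves the inequality for this $\omega$. The derivative
of $M_\omega(p_1)-M_\omega(p_2)$ in $\omega$ is $O(|p_1-p_2|)$, so any
sufficiently fine net $\Omega$ will do.\QED

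\section{The limit $N\to\infty$}

\subsection{The law of large numbers}

Let $r=N^{-\beta}$ with $1/3\le\beta<4/7$. Let
$\bar z_i=(\bar q_i,\bar p_i)$ be the characteristic starting at $z_i$ for
the wave truncated to the scales $h\ge1/N$. Given the wave, these paths are
independent.

\begin{Prop}\label{key}
Uniformly for $1/L\le\kappa\le\kappa_0$, the solution of \eqref{Newton},
\eqref{Maxwell}, \eqref{data} satisfies
\[
\mathbb P\Big(\max_{i\le N}\sup_{t\le T}|z_i(t)-\bar z_i(t)|>N^{-3/14}\Big)\le CN^{-2}.
\]
\end{Prop}

We first deduce the main result from this estimate.

\begin{Theo}\label{main}
Let $r=N^{-\beta}$ with $1/3\le\beta<4/7$, and consider the system
\eqref{Newton}, \eqref{Maxwell} with data \eqref{data}.

\noindent{\rm(i)} Fix $0<\kappa\le\kappa_0$. For almost every wave and almost
every sample $(z_i)$,
\[
\max_{i\le N}\sup_{t\le T}|z_i(t)-Z^\kappa_t(z_i)|\le N^{-1/5}
\qquad\text{for all large }N,
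\]
and $\mu^N_t\to f^\kappa_t$ in the Kantorovich--Rubinstein distance,
uniformly on $[0,T]$. For almost every wave,
$\sup_{t\le T}\|F^N(t)-F^\kappa(t)\|_{L^2}\to0$ in probability.

\noindent{\rm(ii)} Let $\kappa=\kappa_N\to0$ with $\kappa_N\ge1/\log N$. Then
the same conclusions hold with the prescribed smooth solution $(f^0,F^0)$ as
the limit, and with $o(1)$ in place of $N^{-1/5}$.
\end{Theo}

In particular, any fixed number of trajectories converge to independent
Vlasov--Maxwell characteristics.

\Proof{Theorem \ref{main}}
The trajectory estimates follow from Proposition \ref{key}, the
Borel--Cantelli lemma, Fubini's theorem and Corollary \ref{limit}. The
limiting characteristics depend continuously on their initial points, so the
strong law of large numbers gives the convergence of $\mu^N_t$.

Let $F$ be the limit field. The initial fields converge in $L^2$ in
probability, and the currents converge against Lipschitz functions. By
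Duhamel's formula $F^N(t)\to F(t)$ weakly, uniformly in $t$. The kinetic
energies converge, and both systems conserve energy. Hence
$\|F^N(t)\|_{L^2}\to\|F(t)\|_{L^2}$ uniformly. Since $\{F(t):t\le T\}$ is
compact in $L^2$, uniform strong convergence follows.\QED

The rest of this section proves Proposition \ref{key}. Put
$\eta=\min\{4/7-\beta,10^{-2}\}$, let $\nu$ be the power of two in
$[N^{\eta/1000},2N^{\eta/1000})$, and set
\begin{gather*}
\delta=N^{-2/7},\qquad\theta=\delta^{3/2}N^{-\eta},\qquad u_0=\delta^{1/2},
\qquad R=\nu\sqrt\theta,\\
\Gamma=\exp(L^{9/10}),\qquad\ell(t)=\delta e^{\lambda t}.
\end{gather*}
Let $h_0$ be the power of two in $[\nu u_0,2\nu u_0)$, and put
$\rho=\kappa_*h_0^2$. Then $e^{C\lambda}=\Gamma^{o(1)}$,
$\Gamma=\nu^{o(1)}$, $\nu\delta\le\rho\le\nu^2\delta$ and
$R\le\delta^{3/4}$. Moreover
\begin{equation}\label{scales}
\frac1{Nr}\le\theta,\qquad
N\delta^2\theta=N\theta u_0^4=\frac{\theta}{u_0\delta}=N^{-\eta},\qquad
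\frac1{Nr^2}\le\delta^{-1/2}N^{-2\eta}.
\end{equation}

\begin{Rema}\rm
A passage at relative speed $u$ transfers at most $C\theta/u$. The three
small quantities in the middle of \eqref{scales} have the following meanings.
The $N\delta^3$ charges in a ball of radius $\delta$ together transfer less
than $\delta$. Encounters slower than $u_0$ do not percolate. A faster
encounter transfers less than $\delta$. These requirements produce the
exponent $4/7$.
\end{Rema}

\subsection{Statistics of the characteristics}

Put $u_{ij}=|z_i-z_j|$, the distance of the initial points. A pair $i\ne j$
is \emph{slow} if $u_{ij}\le u_0$, and \emph{fast} otherwise. Join a slow
pair by an edge if $\min_t|\bar q_{ij}|\le R$. Call it a \emph{root edge} if
$\min_t|\bar q_{ij}|\le\nu^3\delta$.

A \emph{level} is a number $D=2^l\delta\le R$ with $l\ge0$. The label $j$ is
\emph{$D$-marked} if its component contains a root edge and $j$ lies on an
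edge with $u_{jk}\le\nu\theta/D$. Put
$\mathsf p_D=N^{-3\eta}\delta^{1/2}(\delta/D)^4$ and $K=\lceil8/\eta\rceil$.

\begin{Lemm}\label{iid}
For every wave, the following hold with probability at least $1-CN^{-2}$.

\noindent{\rm(a)} Every component has at most $K$ vertices.

\noindent{\rm(b)} For all $t$ and $b\ge\delta$, every ball of radius $b$
contains at most $CNb^3$ of the $\bar q_j(t)$. At most
$\nu(1+Nb^3\mathsf p_D)$ of these are $D$-marked.

\noindent{\rm(c)} Let $|y|\le R$, $\delta\le b\le\nu^3R$,
$u_0/\nu\le u\le\nu$, and let $J$ be a time interval. Put
$\mathsf n=Nb^2u^3(u|J|+b)$. For each $i$, at most $C\mathsf n+\nu$ labels
$j\ne i$ satisfy
\[
|\bar q_{ji}-y|\le b\quad\text{and}\quad|\bar p_{ji}|\le u
\qquad\text{at some time in }J.
\]
At most $\nu(1+\mathsf n\,\mathsf p_D)$ of these are $D$-marked.

\noindent{\rm(d)} Let $\bar\Phi_{\ell,i}(z)$ be the far force on $\bar z_i$
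from the characteristic starting at $z$. For each $i$,
\[
\int_0^T\Big|\frac1N\sum_{j\ne i}\bar\Phi_{\ell,i}(z_j)
-\int\bar\Phi_{\ell,i}\,f_0\,dz\Big|\,dt\le\delta/\lambda .
\]
\end{Lemm}

\Proof{Lemma \ref{iid}}
Condition on $z_i$. At each time, $\bar z_j$ has density at most
$\|f_0\|_\infty$. If the event in (c) occurs, then by \eqref{short} the
relative momentum stays below $2u$ for a time $b/u$. Testing at times spaced
by $b/u$ bounds its probability by $C\mathsf n/N$.

Similarly, $u_{ij}\le u$ implies $|\bar p_{ij}|\le N^{o(1)}u$ at all times,
by \eqref{bilip}. Hence, for $u\ge\sqrt\theta$,
\begin{equation}\label{edge}
\mathbb P\big(u_{ij}\le u,\ \min_t|\bar q_{ij}|\le b\ \big|\ z_i\big)
\le N^{o(1)}b^2u^4 .
\end{equation}
For $b\ge u$ this follows already from the bound $Cu^6$. Since
$NR^2u_0^4=\nu^2N^{-\eta}$, the expected number of trees with $K$ edges is
at most $CN^{1-K\eta/2}$. This proves (a).

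The unmarked counts follow from Chernoff's inequality. It suffices to check
dyadic $b,u$, and to take positions and times in a grid of mesh $1/N$. So
there are only polynomially many tests.

For the marked counts, consider one test, and let $\mathsf q$ be the
probability that a given label passes it. A \emph{witness} is a tree on at
most $K$ vertices containing a label which passes the test, a root edge, and
an edge with $u_{jk}\le u:=\nu\theta/D$. The two edges may coincide. In (c)
the tree must avoid $i$. Integrating from the leaves with \eqref{edge}, the
expected number of witnesses is at most
\[
N^{o(1)}\,N\mathsf q\;N(\nu^3\delta)^2u^4\,(1+NR^2u_0^4)
\le N\mathsf q\,\mathsf p_D=:\mathsf m .
\]
Witnesses on disjoint sets of labels are independent. So $k$ disjoint ones
exist with probability at most $\mathsf m^k/k!$, which is below $e^{-L^2}$
for $k\ge8\mathsf m+L^2$. On the event (a), every component which contains a
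counted label, except possibly that of $i$, supplies a witness. This proves
(b) and (c).

The summands in (d) are bounded by $C\delta^{-2}$ and have second moment at
most $C/\delta$. At a fixed time, Bernstein's inequality bounds the
probability of a deviation $\delta/(2T\lambda)$ by
$2\exp(-cN\delta^3/\lambda^2)$. Markov's inequality for the measure of the
exceptional times gives (d).\QED

A sample and a wave satisfying (a)--(d) will be called \emph{regular}.

\subsection{The stopping time}

For irregular data put $T_N=0$. Assume now that the data are regular.

The graph $\{u_{ij}\le R\}$ has components of size at most $K$. In each of
them choose the least $U=\Gamma^{3m}\sqrt\theta$, $0\le m\le K^2$, such that
no $u_{ij}$ lies in $(U,\Gamma^3U]$. The relation $u_{ij}\le U$ is then an
equivalence, and we call its classes \emph{cores}. Write $U_i$ for the value
of $U$ belonging to $i$. Cores do not depend on the wave. Labels in
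different cores satisfy $u_{ij}\ge\Gamma^3\max(U_i,U_j)$.

Give a slow pair the allowance $k_{ij}=\Gamma U_i$ if it lies in one core,
and $k_{ij}=\Gamma\theta/u_{ij}$ otherwise. A slow pair has a \emph{contact}
at time $t$ if $|q_{ij}(t)|\le\ell(t)$. Define
\[
D_i(t)=\max\big(\{\delta\}\cup\{k_{ij}:\ i,j\text{ have a contact in }[0,t]\}\big),
\qquad d_i(t)=D_i(t)e^{\lambda t}.
\]
Thus $D_i\le\Gamma U_i$ and $\ell\le d_i=o(R)$. Let $\one_i(t)$ be one if $i$
has had a contact inside its core by time $t$, and zero otherwise. With a
constant $a_0$ fixed in Section \ref{closing}, put
\[
m_i=\big(|\dot p_i|-a_0e^{a_0t}-\delta^{-1/2}\one_i\big)_+ .
\]
Let $T_N\le T$ be the largest time such that
\begin{equation}\label{boot}
|p_i(t)-\bar p_i(t)|+\int_0^tm_i\le d_i(t)
\qquad\text{for all $i$ and all }t\le T_N .
\end{equation}
Up to $T_N$ the paths are admissible, and $|q_i-\bar q_i|\le d_i/\lambda$.

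The next lemma says that a particle with a raised allowance is marked, even
if the marks are computed with a slightly different wave. Primes refer to
the history with the same sample and the wave $W'$.

\begin{Lemm}\label{marks}
Let $W$ and $W'$ both be regular for the sample, and let $t\le T_N'$. Suppose
either that $W'=W$, or that the waves are related as in Lemma \ref{response}
with $h=h_0$ and $s_j'(t)\le s_0+\frac72h_0$. If $D'_j(t)>\delta$, then $j$
is $D$-marked for $W$, where $D$ is the level with $D\le D_j'(t)<2D$. Also
$d_j'(t)\le\nu D$.
\end{Lemm}

\Proof{Lemma \ref{marks}}
Go to the first contact of $j$ in the history $W'$. If the partner had a
strictly earlier contact, go to its first contact, and repeat. After at most
$K$ steps we reach a contact which is the first for both participants. Their
characteristics are then within $3\ell$ of each other.

In the second case, consider these contacts and the one which determines
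$D_j'(t)$. The characteristics involved have phase at most
$s_j'(t)+K\ell+R\le s_0+4h_0$. By \eqref{resp1}, replacing $W'$ by $W$ moves
them by at most $C\rho$. So in both cases all these pairs are edges for $W$,
and the last pair of the chain is a root edge. Finally, $k_{jk}\ge D$ implies
$u_{jk}\le\nu\theta/D$.\QED

We record three consequences. Let $t'\le t\le T_N$ and $b\ge\ell(t)$. By
Lemmas \ref{iid}(b) and \ref{marks},
\begin{equation}\label{ball}
\frac1N\sum_jd_j(t)\,\one\{|q_j(t')-x|\le b\}\le C\ell(t)\,b^3 .
\end{equation}
Indeed, the labels with $D_j(t)=\delta$ have their characteristics in the
ball of radius $2b$. For the others,
\[
\sum_D\frac D\delta\,\nu\big(1+N(b+\nu D)^3\mathsf p_D\big)\le Nb^3,
\]
because $D/\delta\le\delta^{-1/4}$ and $N\delta^3=\delta^{-1/2}$. Testing at
times spaced by $b$ gives, for any 1-Lipschitz curve $x(\cdot)$,
\begin{equation}\label{tube}
\frac1N\sum_jd_j(t)\,\one\Big\{\min_{t'\le t}|q_j(t')-x(t')|\le b\Big\}
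\le C\ell(t)\,b^2 .
\end{equation}
A label with $\one_j(t)=1$ is marked at a level $D\ge\sqrt\theta$, where
$\mathsf p_D\le\delta^{3/2}N^{-\eta}$. Separate the ball of radius $\nu R$
about $x$ from the dyadic shells around it. This gives
\begin{equation}\label{coresum}
\frac{\delta^{-1/2}}N\sum_j\frac{\one_j(t)}{|q_j(t)-x|+r}
\le C\nu^2\delta^{-1/2}\big(\theta+\delta^{3/2}N^{-\eta}\big)\le\delta/\lambda .
\end{equation}
The same three estimates hold for $\bar q_j$. Since $d_j\ge\ell$, the first
two also give the corresponding unweighted counts.

\subsection{Causality}

A rigid charge transmits a signal instantly across its own diameter. A chain
of charges could therefore carry information ahead of a pulse. We show that
such precursors are negligible.

\begin{Lemm}\label{causal}
Let $W,W'$ be regular for the same sample, and let them agree where
$t-\omega\cdot x\le s_0$. If $t\le\min(T_N,T_N')$ and
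$\min(s_i(t),s_i'(t))\le s_0-\delta$, then
$|z_i(t)-z_i'(t)|\le e^{-\delta/r}$.
\end{Lemm}

\Proof{Lemma \ref{causal}}
Write the smeared field of particle $j$ by means of the smeared retarded
Green function $\frac t{4\pi}\int_{S^2}\chi(x-tn)\,dn$. It takes the form
$\int_{-\infty}^t\mathcal K(t-t',x-q_j(t'),p_j(t'))\,dt'$. The kernel
$\mathcal K(t,x,p)$ vanishes unless $||x|-t|\le2r$, and
\[
|\mathcal K|+r|\nabla_x\mathcal K|+|\nabla_p\mathcal K|\le Cr^{-2}(t+r)^{-1}.
\]
For $x=q_i(t)$ the contributing times $t'$ fill an interval of length $O(r)$.
On it $t-t'+r\asymp|q_{ij}(t)|+r$ and $s_j(t')\le s_i(t)+2r$.

By \eqref{ball} and \eqref{scales}, the weights $N^{-1}(|q_{ij}|+r)^{-1}$
have bounded sum. Call $j$ \emph{early} if $s_j(t')>s_i(t)$ for some
contributing $t'\ge0$. Then $q_j(t')$ lies within $C\sqrt r$ of
$q_i(t)-(t-t')\omega$. Since $\sqrt r\ge\ell$, \eqref{tube} shows that at
most $CNr$ labels are early. Splitting at the distance $r^{1/3}$, their total
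weight is $o(1)$. The same holds in the history $W'$.

For a large constant $\Lambda$ put
\[
e_j=\min\{1,\ |p_j-p_j'|+\Lambda|q_j-q_j'|/r\},\qquad
\mathcal E_j=\exp\big(\Lambda(\min(s_j,s_j')-s_0)/r\big).
\]
Let $S$ be the supremum of $e_j/\mathcal E_j$ over all $j$ and
$0\le t\le\min(T_N,T_N')$. It is finite. Until $e_i$ first reaches one, we
have $|s_i-s_i'|\le r/\Lambda$. A source contributing in either history then
satisfies $e_j(t')\le3S\mathcal E_i(t)$, with an extra factor $e^{2\Lambda}$
if it is early. The smeared external field has Lipschitz constant $C/r$. The
smeared difference of the waves is bounded and vanishes for $s\le s_0-2r$.
Hence
\[
|\dot p_i-\dot p_i'|\le\frac Cr
\Big(S\big(1+o(1)e^{2\Lambda}\big)+re^{3\Lambda}\Big)\mathcal E_i .
\]
Since $\int_0^t\mathcal E_i\le Cr\mathcal E_i(t)/\Lambda$, two integrations
give $e_i\le(S/2+o(1))\mathcal E_i$, provided that $\Lambda$ and then $N$ are
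large. This bound persists after $e_i$ reaches one, because $\mathcal E_i$
increases. Thus $S\le1$.\QED

\subsection{Fast encounters}

Define
\[
I_{ij}=\frac1N\int_0^{T_N}\frac{\one\{|q_{ij}|\le\ell\}}{(|q_{ij}|+r)^2}\,dt .
\]
Let $J$ be an interval of length at most $\Gamma^{-1/2}$. Suppose that at
some time in $J$ the vector $e=\bar p_{ij}$ satisfies $|e|\ge\delta$ and
$|\bar q_{ij}|\le\Gamma^{-1/2}|e|$. By \eqref{short},
$\bar p_{ij}=e+o(|e|)$ on $J$. As $Dv$ is positive definite,
\begin{equation}\label{transv}
e\cdot\dot{\bar q}_{ij}\ge c|e|^2\quad\text{on }J.
\end{equation}
If $d_i+d_j=o(|e|)$, the same holds for $q_{ij}$ up to $T_N$. Then the
contribution of $J$ to $I_{ij}$ is at most
\begin{equation}\label{kick}
\frac{C}{N|e|(b+r)},\qquad b=\min_{J\cap[0,T_N]}|q_{ij}| .
\end{equation}

The following estimate is the only place where the randomness of the wave is
used.

\begin{Prop}\label{fast}
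For every sample, outside a set of waves of probability $N^{-2}$,
\[
\sum_{j:\,u_{ij}>u_0}I_{ij}\le C\,d_i(T_N)/\lambda\qquad\text{for all }i.
\]
\end{Prop}

\Proof{Proposition \ref{fast}}

\smallskip\noindent\emph{Step 1: types of encounters.}
Cover $[0,T]$ by $[0,\delta]$ and consecutive intervals of the form
$[t,t+\min(t,\Gamma^{-1/2})]$. There are $N^{o(1)}$ of them. Fix one such
interval $J$, a label $i$, a direction $\omega\in\Omega$, a dyadic
$u\in[u_0/\nu,C]$, and a length $b\le C\rho$.

An \emph{encounter} with $j$ is a time $0<t\le T_N$ in $J$ at which
\[
|q_{ij}|\le b,\qquad u/2<|\bar p_{ij}|\le u,\qquad
\omega\text{ is adapted to }(\bar p_i,\bar p_j).
\]
We fix also one of two kinds of encounter, with parameters $D$ and $\gamma$.
\begin{itemize}
\item First kind: $d_j(t)\le d_i(t)\le D$, for a given
$D=2^l\delta\le\delta^{3/4}$. Here $\gamma=1$.
\item Second kind: $d_i(t)<d_j(t)$. Here $D=\delta^{3/4}$ and
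$\gamma=\delta^{1/4}$.
\end{itemize}
In both cases $d_i,d_j\le D$ at the encounter. Let $X(b)$ be the number of
labels $j$ having an encounter. For the first kind we shall estimate $X(b)$
only for those waves with $d_i(T_N)\le D<2d_i(T_N)$. Thus always
$\delta\le\gamma D\le2d_i(T_N)$.

Put $h_n=h_0\nu^{-n}$ and $\sigma_n=u\kappa_*h_n^2$. We use the generations
$n=0,\dots,m$ for which
\begin{equation}\label{stage}
uh_n\ge\nu^{20}D .
\end{equation}
Their number is bounded independently of $N$. The case where there are none
is treated in Step 6. For these generations,
\begin{equation}\label{small}
h_n\ge\nu^3\rho,\qquad Dh_n\le\nu^{-3}\sigma_n,\qquad h_n\le\nu^{-3}u .
\end{equation}

\smallskip\noindent\emph{Step 2: candidates.}
Let $(n,k)$ denote the pulse of direction $\omega$ and scale $h_n$ which
starts at $kh_n$. Its \emph{target} is the phase interval
$[(k+2)h_n,(k+3)h_n)$. Its \emph{children} are the pulses of generation $n+1$
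whose targets lie in its own. Fix a residue of $k$ modulo $6$ for each
generation. A pulse is \emph{active} if it has the chosen residue and either
$n=0$ or it is a child of an active pulse. For every phase, some choice of
residues puts it in an active target of generation $m$. Losing a constant
factor, we may thus count only encounters with $s_i(t)$ in such a target.

Condition on all inactive amplitudes. Divide the square of each active
amplitude into $N^2$ equal cells, and condition on the position within the
cell. Only finitely many pulses affect the particles, so we are left with a
finite product space. Reveal the active amplitudes in the order of their
starting phases.

A \emph{continuation at $(n,k)$} is any wave obtained by changing the active
pulses which start at or after $kh_n$. Let $\cC(n,k)$ be the set of
\emph{candidates}: the labels $j$ for which some continuation has an
encounter with $s_i$ in the target of $(n,k)$. This set is known before the
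amplitude of $(n,k)$ is revealed. It contains the candidates of the active
children of $(n,k)$. It also contains the labels which actually have an
encounter in its target.

\smallskip\noindent\emph{Step 3: one pulse removes most candidates.}
Write $h=h_n$, $\sigma=\sigma_n$ and $s_0=kh$. Suppose that $b\le\sigma$ and
$\inf J\ge C_1h$, where $C_1$ is a large constant. Let two continuations
$W,W'$ have encounters with the same $j$ in the target, at times $t\le t'$.
Let $\Delta a$ be the difference of their amplitudes at $(n,k)$. We claim that
\begin{equation}\label{anti}
|\Delta a|\le C(b/\sigma+\nu^{-2}),\qquad|s_i(t)-s_i'(t')|\le\nu^{-2}h .
\end{equation}

Lemma \ref{response} applies to the two waves, since no coarser active pulse
starts in $[s_0,s_0+5h]$. By the choice of $C_1$, both particles start at
phases below $s_0-h$. When they reach this phase, a time $O(h)$ before $t$,
their characteristics agree in the two histories. By Lemma \ref{causal},
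their positions then agree up to $e^{-\delta/r}$. From there until $t$, their
velocities differ from those of their characteristics by at most $D$.

On the target,
$\Delta\Psi_\omega=\kappa h^2(\log h)^{-2}(\Delta a+O(\nu^{-2}))$, the error
coming from finer pulses. The phases of the two characteristics at time $t$
differ from $s_i(t)$ by $O(b+D)$. Hence \eqref{resp2} and \eqref{small} give
\begin{equation}\label{shift}
q_{ij}(t)-q_{ij}'(t)=\frac{\kappa h^2}{(\log h)^2}
\big(M_\omega(\bar p_i)-M_\omega(\bar p_j)\big)\Delta a+O(b+\nu^{-2}\sigma).
\end{equation}
In particular $|q'_{ij}(t)|\le C\sigma$. Likewise
$|q_i(t)-q_i'(t)|\le C\kappa_*h^2$, and so $t'-t\le Ch$.

Let $v_*=v(\bar p_i'(t'))-v(\bar p_j'(t'))$. By \eqref{short} and
\eqref{small}, $\dot q_{ij}'=v_*+O(\nu^{-2}u)$ on $[t,t']$. Since
$|q'_{ij}(t')|\le b$, we get $t'-t\le C\sigma/u$. This proves the second
claim. It also shows that the projection of $q'_{ij}(t)$ onto $v_*^\perp$ is
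$O(b+\nu^{-2}\sigma)$. The momenta in \eqref{shift} differ from
$\bar p_i'(t'),\bar p_j'(t')$ by $O(h)$, so we may replace them by these.
Projecting \eqref{shift} and using Lemma \ref{dir} proves the first claim.

Suppose $b\le\sigma_{n+1}=\nu^{-2}\sigma_n$. By \eqref{anti}, a candidate at
$(n,k)$ is a candidate of at most one active child, and this happens with
conditional probability at most $C\nu^{-4}$. If instead
$\sigma_{n+1}\le b\le\sigma_n$, it has an actual encounter in the target
with conditional probability at most $Cb^2/\sigma_n^2$.

\smallskip\noindent\emph{Step 4: counting candidates.}
Let the actual wave $W$ be regular. Call $(n,k)$ \emph{reached} if
$(k+2)h_n\le s_i(T_N)$. Ancestors of reached pulses are reached. Let
$j\in\cC(n,k)$ for a reached pulse, with continuation $W'$ and encounter time
$t'$. Apply \eqref{resp1} and Lemma \ref{marks} at the ancestor of generation
zero. At time $t'$, the characteristics of $i$ and $j$ for $W$ and $W'$
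differ by $O(\rho)$ in position, and $u/4\le|\bar p_{ij}(t')|\le2u$.
Moreover, either $d'_j(t')\le\rho$, or $j$ is $D^*$-marked for $W$ and
$d_j'(t')\le\nu D^*$ for some level $D^*$.

For the second kind, the marked alternative holds and $d_i'<d_j'$. Hence
$|\bar q_{ji}(t')|\le\nu^3D^*$.

For the first kind, put $y(t)=(q_i-\bar q_i)(\min(t,T_N))$. This function is
$D$-Lipschitz. Let $t_0$ be the first time at which $s_i'\ge(k-1)h_n$. Since
the pulse is reached, Lemma \ref{causal} shows that $t_0\le T_N$, and that
$q_i'-\bar q_i'$ equals $y$ at $t_0$ up to $e^{-\delta/r}$. At time $t'$ they
thus differ by at most $CDh_n\le C\rho$. Consequently
$|\bar q_{ji}(t')-y(t')|$ is at most $C\rho$ in the first alternative and at
most $\nu^3D^*$ in the marked one.

Now apply Lemma \ref{iid}(c) and sum over $D^*$. For the first kind, cut time
into pieces of length $\rho/D$ and freeze $y$ on each piece. We find that the
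number of these labels with $t'$ in an interval $J'$ of length at least
$\rho/u$ is at most
\begin{equation}\label{count}
C\gamma N\rho^2u^4|J'|+\nu^3\gamma D/\delta .
\end{equation}
For actual encounters one takes $W'=W$, and \eqref{count} holds without
\eqref{stage}.

The phase $\bar s_i(t')$ lies within $h_n$ of the target. Hence every reached
pulse has
\[
|\cC(n,k)|\le B_n:=C\gamma N\rho^2u^4h_n+\nu^3\gamma D/\delta .
\]
In all cases $|\bar q_{ij}(t')|\le C(\rho+D)$. By \eqref{transv} this
confines $t'$, for a given $j$, to an interval of length $h_n$. So each $j$
is a candidate for at most $C$ reached pulses of a given generation.

\smallskip\noindent\emph{Step 5: descent through the generations.}
Let $X_n$ be the sum of $|\cC(n,k)|$ over the reached active pulses of
generation $n$. We apply Lemma A.2 to the numbers of surviving candidates in
Step 3, replaced by zero whenever $|\cC(n,k)|>B_n$. The reached pulses form
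an initial segment, and no replacement occurs on it. Outside a set of
probability $Ce^{-L^2}$, for generations with $C_1h_n\le\inf J$ we get
\begin{align*}
X_{n+1}&\le C\nu^{-4}X_n+L^2B_n&&(n<m,\ b\le\sigma_{n+1}),\\
X(b)&\le C(b/\sigma_n)^2X_n+L^2B_n&&(\sigma_{n+1}\le b\le\sigma_n).
\end{align*}
Also $X(b)\le X_n$ always.

Start at the first $n$ with $C_1h_n\le\inf J$. If this is $n=0$, then $X_0$
is bounded by $C$ times \eqref{count} with $J'=J$. If $n>0$, then
$|J|\le C_1\nu h_n$, so $X_n\le C\nu B_n$. If there is no such $n$, then
$|J|\le C_1h_m$ and $X(b)\le CB_m$. Iterating, we obtain for $b\ge\sigma_m$
\begin{equation}\label{Xb}
X(b)\le C\gamma Nb^2u^2|J|+\nu^6\sum_{n\le m}B_n\min\{1,b^2/\sigma_n^2\}.
\end{equation}
We need this only for $b=2^l\sigma_m\le C\rho$. There are at most $N^2$
choices of all the parameters, so it holds for all of them outside a set of
probability $N^{-2}$.

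\smallskip\noindent\emph{Step 6: summation.}
Let a fast pair $i,j$ contribute to $I_{ij}$ on $J$. At its closest approach
in $J\cap[0,T_N]$, \eqref{bilip} gives $|\bar p_{ij}|\ge2u_0/\nu$. Assign to
$j$ the type $(u,\omega,\text{kind})$ of that moment, or of a slightly later
one if the moment is $t=0$. By \eqref{kick}, one type contributes at most
\begin{equation}\label{sum}
\frac{C\theta}uX(\sigma_m)+\frac C{Nu}\sum_b\frac{X(b)}{b+r},
\end{equation}
where the sum is over $b=2^l\sigma_m\le4\ell(\sup J)$ with $l\ge1$. We insert
\eqref{Xb} and use $uh_m\le\nu^{21}D$, $D^2\le\delta^{3/2}$ and
\eqref{scales}.

The first term of \eqref{Xb} contributes $Cu|J|\ell(\sup J)$ to the sum over
$b$. To the first term of \eqref{sum} it contributes
\[
C\gamma N\theta u\sigma_m^2\le C\gamma N\theta h_0(uh_m)^3
\le C\nu^{64}N^{-\eta}\gamma D .
\]
The first term of $B_n$ contributes to the two parts of \eqref{sum} at most
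\[
C\nu^6\gamma N\rho^2u^3h_m\theta\le C\nu^{31}N^{-\eta}\gamma D
\qquad\text{and}\qquad
C\nu^6\frac{\gamma\rho^2u^2}{\kappa_*h_n}\le C\nu^{-9}\delta .
\]
The second term of $B_n$ contributes at most
$CL\nu^9\gamma D\theta/(u\delta)\le\nu^{11}N^{-\eta}\gamma D$.

If no generation satisfies \eqref{stage}, then $uh_0<\nu^{20}D$. Use
\eqref{count} with $J'=[0,T]$, and bound each passage by $C\theta/u$. The
result is at most
$C\gamma N\theta h_0(uh_0)^3+C\nu^4N^{-\eta}\gamma D$, which obeys the same
bounds.

The terms $Cu|J|\ell(\sup J)$, summed over the types and over the intervals
meeting $[0,T_N]$, give $C\ell(T_N)/\lambda$. All other terms together give at
most $N^{o(1)}\nu^{-9}d_i(T_N)$.\QED

\subsection{Proof of Proposition \ref{key}}\label{closing}

Assume that the data are regular and that the conclusion of Proposition
\ref{fast} holds. We show that at $t=T_N$ the left side of \eqref{boot} is
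$o(d_i(T_N))$, uniformly in $i$. That side is continuous and $d_i$ is
nondecreasing, so this forces $T_N=T$. Since $d_i=o(R)$ and
$R\le N^{-3/14}$, the proposition follows. Below, $d_i^*=d_i(T_N)$ and
$\ell^*=\ell(T_N)$.

\smallskip\noindent\emph{Contacts outside the core.}
Let $i,j$ have a contact and lie in different cores. Then
$d_i^*+d_j^*\le\Gamma^{-3/2}u_{ij}$. By \eqref{bilip},
$|\bar p_{ij}|\ge e^{-C\lambda}u_{ij}$ at every contact. Applying
\eqref{kick} on $C\Gamma^{1/2}$ intervals gives
$I_{ij}\le\Gamma^{-1/3}k_{ij}$. Every contact is an edge, so there are at
most $K$ such $j$. With Proposition \ref{fast},
\begin{equation}\label{near}
\sum_{j\notin\,{\rm core}(i)}I_{ij}\le Cd_i^*/\lambda .
\end{equation}

\smallskip\noindent\emph{Radiation due to large accelerations.}
We have $|\dot p_j|\le a_0e^{a_0t}+n_j$, where
$n_j=m_j+\delta^{-1/2}\one_j$ for $t\ge0$ and $n_j=0$ for $t<0$. Let $\Xi$,
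$\tau$ and $w$ be as in Lemma \ref{compare}, for the pairs
$((q_i-\xi,p_i),z_j)$ and $(\bar z_i,\bar z_j)$. We claim that
\begin{equation}\label{rad}
\frac1N\sum_j\int_0^{T_N}\!\!\int\chi(\xi)\big(|\Xi|^{-1}+w\big)\,n_j(\tau)\,d\xi\,dt
\le C\ell^*/\lambda .
\end{equation}
The part due to $\one_j$ is covered by \eqref{coresum}. For the rest, let
$b_j$ and $\bar b_j$ be the minima of $|q_{ij}|$ and $|\bar q_{ij}|$ on
$[0,T_N]$. They differ by at most $R$. Change variables from $t$ to $\tau$,
which never exceeds $T_N-cb_j+Cr$. By \eqref{boot} the contribution is at
most
\[
\frac CN\sum_jd_j^*\Big(\frac{e^{-c\lambda b_j}}{b_j+r}
+\frac{e^{-c\lambda\bar b_j}}{\bar b_j+r}\Big)
\le C\ell^*\big(N\ell^{*2}\theta+1/\lambda\big).
\]
The inequality follows from \eqref{tube} by dyadic summation. With
\eqref{scales} this proves \eqref{rad}.

Also $\int_0^{T_N}|\dot p_j|\le C\delta^{-1/2}$. So the integrals in Lemma
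\ref{inst}, divided by $N$, are at most
\begin{equation}\label{self}
C\theta\delta^{-1/2}=C\delta N^{-\eta}.
\end{equation}
In particular this bounds the time integral of the absolute self-force.

\smallskip\noindent\emph{The integral of $m_i$.}
Estimate \eqref{force} by \eqref{LW}. By \eqref{ball}, the external field and
the terms $H$ with $|q_{ij}|>\ell$ contribute at most $C$. The part
$a_0e^{a_0\tau}$ of the accelerations contributes at most
\[
\frac{Ca_0e^{a_0t}}N\sum_j\frac{e^{-ca_0|q_{ij}|}}{|q_{ij}|+r}
\le Ca_0e^{a_0t}\big(a_0^{-2}+o(1)\big).
\]
These constants do not depend on $a_0$. Fix $a_0$ so large that the two
contributions add up to at most $a_0e^{a_0t}$. The terms $H$ from contacts
inside the core contribute at most $CK\one_i/(Nr^2)\le\delta^{-1/2}\one_i$.
What remains is covered by \eqref{near}, \eqref{rad} and \eqref{self}. Hence
$\int_0^{T_N}m_i\le Cd_i^*/\lambda$.

\smallskip\noindent\emph{The momenta.}
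Compare the far forces by Lemma \ref{compare}. Here
$\alpha\le C(d_i+d_j)/\lambda$ and $\alpha'\le d_je^{-\lambda|\Xi|}$. Sum
\eqref{UV} over dyadic shells, using \eqref{ball} for $q_j$ and for
$\bar q_j$. Apart from the terms in \eqref{rad}, this gives
\[
\frac1N\sum_j|U|\le Cd_i/\lambda,\qquad\frac1N\sum_j|V|\le CLd_i/\lambda .
\]
Since $\int_0^td_i\le d_i(t)/\lambda$, the resulting impulse is
$O(L^{-1/2}d_i^*)$. The external fields give $O(d_i^*/\lambda)$, by
\eqref{UVW} and the smoothness of $F^{\rm in}$. Lemma \ref{iid}(d) replaces
the far forces of the characteristics by their mean. The near part of the
mean force is $O(\ell)$ and has integral $O(\ell^*/\lambda)$.

The near part of $\Phi_{ij}$ vanishes unless $|q_{ij}|\le\ell$. Outside the
core it is covered by \eqref{near} and \eqref{rad}. Inside the core we may
replace it by $\Phi^0_{ij}$. The error is bounded by \eqref{self} plus the
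far force of a single pair, which is $O(1/(N\delta^2))=O(\delta^{3/2})$.

Let $\mathcal S$ be the set of labels connected to $i$ by contacts inside its
core up to time $T_N$, including $i$. We have shown that, for $t\le T_N$,
\begin{equation}\label{final}
p_i(t)-\bar p_i(t)=\frac1N\sum_{j\in\mathcal S}\int_0^t\Phi^0_{ij}
+O(L^{-1/2}d_i^*).
\end{equation}
If $\mathcal S=\{i\}$, we are done.

Otherwise all $j\in\mathcal S$ have the same $d_j^*=\Gamma Ue^{\lambda T_N}$
and satisfy \eqref{final}. Apply Lemma A.1 with $x_j=p_j-\bar p_j$,
$Y_{jk}(t',t)=\frac1N\int_{t'}^t\Phi^0_{jk}$ and $g=CL^{-1/2}d_i^*$.
Hypothesis (i) is \eqref{final}, and (ii) follows from Lemma \ref{inst} and
\eqref{self}. For (iii), note that $|\bar p_{jk}|\le2e^{C\lambda}U=o(g)$. So
for small $c_0$ its assumption gives $e\cdot\dot q_{jk}\ge c|e|^2$. Then
$|Y_{jk}|\le C\theta/|e|\le g$, because $g\gg\sqrt\theta$. The lemma yields
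$|p_i-\bar p_i|\le C_Kg=o(d_i^*)$.\QED

\section*{Appendix}

\subsection*{A.1\quad Momentum balance in a small group}

\noindent\textbf{Lemma A.1.} \textit{Let $x_1,\dots,x_k$ be continuous
$\RR^3$-valued functions on a compact interval, and let $g,c_0>0$. Suppose
that for all $t'\le t$ there are vectors $Y_{jl}=Y_{jl}(t',t)$, $j\neq l$,
such that}
\begin{itemize}
\item[(i)] $|x_j(t)-x_j(t')-\sum_{l\ne j}Y_{jl}|\le g$;
\item[(ii)] $|Y_{jl}+Y_{lj}|\le g$;
\item[(iii)] \textit{$|Y_{jl}|\le g$ whenever $|x_j-x_l-e|\le c_0|e|$ on
$[t',t]$ for a fixed vector $e$ with $|e|\ge g$.}
\end{itemize}
\textit{Then each $x_j$ has oscillation at most $C_kg$, where $C_k$ depends
only on $k$ and $c_0$.}

\Proof{Lemma A.1}
We may assume $c_0\le1$. We use induction on $k$, with $C_1=1$. Put
$G=4kC_{k-1}g/c_0$. Let $t_*$ be the first time at which the set $\{x_j\}$
has diameter at least $kG$. By (i) and (ii), the mean of the $x_j$ varies by
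at most $kg$. So before $t_*$, or throughout if there is no such time, the
oscillations are at most $2kG+kg$.

At $t_*$ the points split into two nonempty groups at mutual distance at
least $G$. As long as every $x_j$ stays within $c_0G/2$ of $x_j(t_*)$, (iii)
applies to all pairs from different groups. Each group then satisfies the
hypotheses with $kg$ in place of $g$. By induction its members move by at
most $C_{k-1}kg=c_0G/4$. By continuity this holds up to the end of the
interval.\QED

\subsection*{A.2\quad A maximal inequality}

\noindent\textbf{Lemma A.2.} \textit{Let $Y_k\in[0,B]$ be
$\mathcal F_{k+1}$-measurable, for a filtration $(\mathcal F_k)$. With
probability at least $1-e^{-L^2}$, simultaneously for all $n$,}
\[
\sum_{k\le n}Y_k\le2\sum_{k\le n}\mathbb E[Y_k\,|\,\mathcal F_k]+L^2B .
\]

\Proof{Lemma A.2}
Since $e^x\le1+2x$ on $[0,1]$, the process
$\exp\big(B^{-1}\sum_{k\le n}(Y_k-2\mathbb E[Y_k|\mathcal F_k])\big)$ is a
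supermartingale starting at one. Apply the maximal inequality for nonnegative
supermartingales.\QED

\end{document}
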